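\documentclass[12pt,twoside]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}[defn]{Remark}
\newtheorem{question}[defn]{Question}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\AA{\mathcal A}
\def\HH{\mathcal H}
\def\II{\mathcal I}
\def\OO{\mathcal O}
\def\PP{\mathcal P}
\def\SS{\mathcal S}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[A Numerical Criterion for Walls]{Bridgeland Stability on Threefolds -\\ A Numerical Criterion for Almost All Walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

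\begin{abstract}
We determine, asymptotically in each rank, which Chern characters on $\P^3$ are those of Bridgeland stable objects. The generalized Bogomolov inequality of Bayer, Macr\`i, and Toda does not give the answer, even to leading order. We prove stronger inequalities with periodic correction terms on every threefold on which their inequality holds. Conversely, on $\P^3$ at large volume, every class satisfying the new inequalities with an arbitrarily small fixed margin is the class of a stable object. This gives a numerical criterion that decides all but a vanishing proportion of the potential walls along a path of stability conditions, and an asymptotic count of the destabilizing classes. In tilt stability, the same method improves the known bound on the third Chern character on every smooth projective threefold.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

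\section{Introduction}

On $\P^2$, the Chern characters of stable sheaves were classified by Dr\'ezet and Le Potier \cite{DLP85}, and Li and Zhao \cite{LZ19} derived a numerical criterion for the walls in Bridgeland stability. Wall crossing on threefolds was first carried out by Schmidt \cite{Sch15}. He asked whether the moduli spaces are quasi-projective, and whether there is a numerical criterion for the walls along a path of stability conditions \cite[Question 1.4]{Sch15}. Stability conditions are now known to exist on all smooth projective varieties \cite{Li26}, and projectivity has been proved in great generality \cite{NTT26}. Walls on $\P^3$, on the other hand, have been determined only for particular classes; see for example \cite{JM19, JMM21, BM25}. In this article we answer the question about walls on $\P^3$ asymptotically, for arbitrary classes and paths.

A numerical wall is an actual wall when two given classes are both represented by semistable objects. The problem is therefore to describe the classes of semistable objects. Let $(X,H)$ be a polarized smooth projective threefold. We regard a class $v$ as a linear form on polynomials $p(\tau)$ of degree at most three by
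\[
p(v) = \frac{1}{H^3}\sum_{k=0}^3 p^{(k)}(0)\, H^{3-k}\cdot \ch_k(v).
\]
Evaluation at $a \in \R$ is denoted by $\delta_a$. For $a \in \Z$ it is the class of $\OO(aH)$. For $t = (t_1 < t_2 < t_3)$ put
\[
f_t = \tfrac16(\tau - t_1)(\tau - t_2)(\tau - t_3), \qquad A = t_2 - t_1, \qquad B = t_3 - t_2.
\]
Assume that the BMT inequality of \cite{BMT14} holds on $(X,H)$. For any of the resulting stability conditions, the semistable objects of a given finite slope form a category $\PP_t$ that depends only on such a triple $t$. The class of $E \in \PP_t$ satisfies $f_t(v) = 0$, so it can be written uniquely as
\begin{equation}\label{eq:coordinates}
v = x_1\delta_{t_1} - x_2\delta_{t_2} + x_3\delta_{t_3}.
\end{equation}
The quadratic inequalities of \cite{BMT14, BMS16} say that $x_1,x_2,x_3 \geq 0$. This description is due to Li \cite{Li25}, and we recall it in Section \ref{sec:basic}.

Let $\eta_{A,B}\colon \R \to \R_{\geq 0}$ be the function of period one whose graph over $[0,1]$ consists of the points
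\begin{equation}\label{eq:eta}
\left(\frac{k(A+B+w)}{B(A+B)},\ \frac{kw}{A(A+B)}\right), \qquad k,w \geq 0, \quad k^2 + 3w^2 + 2(2A+B)w = B^2.
\end{equation}
It vanishes exactly at the integers, and depends only on the ratio $A/B$.

\begin{thm}[See Section \ref{sec:inequalities}]\label{thm:necessary}
Assume that the BMT inequality holds on $(X,H)$. Then every $E \in \PP_t$ satisfies
\[
x_1 \geq \rk H^{-2}(E) + \eta_{A,B}(x_3), \qquad x_3 \geq \rk H^0(E) + \eta_{B,A}(x_1).
\]
In particular, there are integers $n_1, n_3 \geq 0$ such that
\begin{equation}\label{eq:criterion}
n_1 + n_3 \geq \ch_0, \qquad x_1 \geq n_1 + \eta_{A,B}(x_3), \qquad x_3 \geq n_3 + \eta_{B,A}(x_1).
\end{equation}
\end{thm}

On $\P^3$ there are no further restrictions at large volume. We say that \eqref{eq:criterion} holds \emph{with margin $\varepsilon$} if it remains true after adding $\varepsilon$ to the right hand sides of the last two inequalities.

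\begin{thm}[See Section \ref{sec:p3}]\label{thm:sufficient}
For every $\varepsilon > 0$ there is a number $N_0$ with the following property. Let $t$ satisfy $t_3 - t_1 \geq N_0$ and $\varepsilon \leq A/B \leq 1/\varepsilon$. Let $v \in K_0(\P^3)$ be a class with $f_t(v) = 0$ and $x_1,x_2,x_3 \leq 1/\varepsilon$ for which \eqref{eq:criterion} holds with margin $\varepsilon$. Then $\PP_t$ contains a stable object of class $v$.
\end{thm}

The object has exactly the class $v$, rather than a multiple of it, and $t$ is not perturbed. The numbers $x_i$ and $A/B$ are unchanged when $t$ is multiplied by $N$ and $\ch_k$ by $N^k$. This is the natural scaling for curves of degree $N^2$, or for $N^3$ points.

Let $\SS_t \subset \Z \times \R^3$ be the set of real classes of integral rank with $f_t(v) = 0$ that satisfy \eqref{eq:criterion}. By the two theorems, a decomposition $v = w + (v-w)$ can give a wall at $t$ only if both summands lie in $\SS_t$, and at large volume it does give one if they lie there with a margin. The undecided cases are negligible in the following sense.

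\begin{thm}[See Theorem \ref{thm:walls}]
Let $\gamma$ be a smooth path of Bayer--Macr\`i--Toda stability conditions on $\P^3$, and let $\overline v \in \Z\times\R^3$ have central charge in the open upper half plane along $\gamma$. Let $\Omega$ be the set of $w$ such that $w$ and $\overline v - w$ lie in $\SS_t$ for the triple $t$ of $\overline v$ at some point of $\gamma$. If $\gamma$ and $\overline v$ are rescaled by $N$, then the number of classes that define actual walls on the path is $\vol(\Omega) N^6 + o(N^6)$.
\end{thm}

The analogous inequality in tilt stability is simpler, and needs no assumption on $X$. Li, Liu, Perry, and Zhao \cite[Theorem 1.1]{LLPZ26} proved that there is a constant $\mathsf C = \mathsf C(X,H) \geq 0$ such that all $\nu_{\alpha,\beta}$-semistable objects with $\nu_{\alpha,\beta} = 0$ satisfy
\begin{equation}\label{eq:LLPZ}
\ch_3^\beta \leq \frac{\alpha^2}{6}H^2\cdot\ch_1^\beta + \mathsf C\sqrt{\overline\Delta}, \qquad \overline\Delta = (H^2\cdot\ch_1)^2 - 2(H^3\cdot\ch_0)(H\cdot\ch_2).
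\end{equation}
The BMT inequality is the statement that $\mathsf C = 0$ is possible.

\begin{thm}[See Section \ref{sec:tilt}]\label{thm:tilt}
Let $\mathsf C \geq 0$ be any constant for which \eqref{eq:LLPZ} holds on $(X,H)$. Let $E$ be $\nu_{\alpha,\beta}$-semistable with $\nu_{\alpha,\beta}(E) = 0$, and let $\varphi$ be the fractional part of $H^2\cdot\ch_1^{\beta-\alpha}(E)/(2\alpha H^3)$. Then
\[
\ch_3^\beta(E) \leq \frac{\alpha^2}{6}H^2\cdot\ch_1^\beta(E) - \frac{\alpha^3H^3}{3}\varphi(1-\varphi^2) + \mathsf C\sqrt{\overline\Delta(E)}.
\]
\end{thm}

Under the scaling above, the new term has order $N^3$, like the main term, while the last term has order $N$.

\subsection{Ingredients}

The correction terms come from the integrality of the rank. Formula \eqref{eq:coordinates} resembles a pure resolution by three line bundles in the sense of Boij--S\"oderberg theory \cite{ES09}. A fraction of a line bundle does not exist, and it turns out that the best replacement for the fractional parts is the structure sheaf of a surface. More precisely, $\SS_t$ is the monoid generated by three line bundles and two families of such sheaves, all with real degrees (Proposition \ref{prop:monoid}). Remainder terms of a similar nature are familiar from genus bounds for space curves \cite{GP78, MS20}.

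The inequalities are proved by moving the stability condition until the object is destabilized, and inducting on a discriminant. This strategy goes back to \cite{Mac14} and \cite[Section 5]{BMS16}. Here we move two of the three numbers $t_i$ at a time, and each of the three choices gives a different piece of information. For existence, we realize the generators of $\SS_t$ by objects that behave like simple objects up to zero dimensional sheaves. They are then joined into one stable object by an elementary modification at finitely many points.

\subsection{Further Questions}

Our answer is not exact. Theorem \ref{thm:sufficient} says nothing at small volume or very close to the boundary of $\SS_t$, and its proof does not give a value for $N_0$. Condition \eqref{eq:criterion} ignores exceptional bundles of higher rank, which should play a role there, as they do on $\P^2$.

\begin{question}
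Is there an exact criterion near the boundary of $\SS_t$ in terms of exceptional bundles on $\P^3$?
\end{question}

\begin{question}
Do line bundles and structure sheaves of hypersurfaces also generate the asymptotic monoid of semistable classes on $\P^n$ for $n \geq 4$?
\end{question}

\subsection{Organization of the Article}

Section \ref{sec:basic} collects the facts on stability conditions that we need. Theorem \ref{thm:tilt} is proved in Section \ref{sec:tilt}, and its proof is the model for that of Theorem \ref{thm:necessary} in Section \ref{sec:inequalities}. Section \ref{sec:p3} contains the construction of stable objects on $\P^3$. Walls are counted in Section \ref{sec:walls}.

\subsection{Notation}
\begin{center}
\begin{tabular}{ r l }
$(X,H)$ & polarized smooth projective threefold over $\C$ \\
$H^i(E)$ & cohomology sheaves of $E \in D^b(X)$ \\
$\HH^i_\beta(E)$ & cohomology objects with respect to $\Coh^\beta(X)$ \\
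$\rho_i(E)$ & the rank of $H^{i-3}(E)$, for $i = 1,2,3$ \\
$\mu$, $\mu^{\pm}$ & the slope $H^2\cdot\ch_1/(H^3\cdot\ch_0)$, and its largest and \\ & smallest value on Harder--Narasimhan factors \\
$E^\vee$ & the derived dual of $E$
\end{tabular}
\end{center}

\section{Constructions and Basic Properties}\label{sec:basic}

\subsection{The Double Tilt}

For $\alpha > 0$ and $\beta \in \R$ we write
\[
q = (q_1,q_2) = (\beta-\alpha,\beta+\alpha), \qquad g_q = \tfrac12(\tau-q_1)(\tau-q_2).
\]
The heart $\Coh^\beta(X)$ is generated by sheaves with $\mu^- > \beta$ and shifts $F[1]$ of sheaves with $\mu^+ \leq \beta$. Torsion sheaves have slope $+\infty$. The tilt slope is $\nu_{\alpha,\beta}(E) = g_q(E)/(\tau-\beta)(E)$. Tilt semistable objects satisfy $\overline\Delta \geq 0$. In the parameters $(\alpha,\beta)$, stability is open and semistability is closed. A tilt semistable object $E$ of finite slope has a finite filtration with stable factors $E_i$ of the same slope, and $\sum \overline\Delta(E_i)^{1/2} \leq \overline\Delta(E)^{1/2}$. See \cite{BMT14}, \cite[Appendices A and B]{BMS16}, and \cite[Section 2]{LLPZ26}.

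The heart $\AA_q$ consists of the objects $E$ with $\HH^i_\beta(E) = 0$ for $i \neq -1,0$, such that all tilt Harder--Narasimhan slopes of $\HH^0_\beta(E)$ are positive and all those of $\HH^{-1}_\beta(E)$ are non positive. Such an object has cohomology sheaves in degrees $-2,-1,0$, and $H^{-2}(E)$ is torsion free.

\begin{lem}\label{lem:slopes}
Let $T \in \Coh^\beta(X)$. If all tilt Harder--Narasimhan slopes of $T$ are non negative, then $\mu^-(H^0(T)) \geq q_2$. If they are all non positive, then $\mu^+(H^{-1}(T)) \leq q_1$. In particular, any $E \in \AA_q$ satisfies $\mu^+(H^{-2}(E)) \leq q_1$ and $\mu^-(H^0(E)) \geq q_2$.
\end{lem}

\begin{proof}
This is standard. In the first case we may assume that $H^0(T)$ is not torsion. Its last Harder--Narasimhan factor $G$ is a quotient of $T$ in $\Coh^\beta(X)$. The Bogomolov inequality gives $0 \leq g_q(G) \leq \rk(G)\, g_q(\mu(G))$, and $\mu(G) > \beta$. In the second case, apply the same argument to the subobject $G[1] \subset T$, where $G$ is the first Harder--Narasimhan factor of $H^{-1}(T)$.
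\end{proof}

\subsection{The Categories $\PP_t$}

Except in Section \ref{sec:tilt}, we assume from now on that the BMT inequality holds on $(X,H)$. This is the case for $\P^3$ \cite{Mac14}, for all Fano threefolds of Picard rank one \cite{Li19}, and for abelian threefolds \cite{MP16, BMS16}. We say that $q$ \emph{interlaces} $t$ if $t_1 < q_1 < t_2 < q_2 < t_3$.

\begin{thm}[{\cite[Theorem 8.2 and Proposition 8.10]{BMS16}}]
For $q$ interlacing $t$, the pairs $\sigma_{q,t} = (\AA_q, -f_t + \sqrt{-1}\, g_q)$ form a continuous family of Bridgeland stability conditions with the support property.
\end{thm}

In \cite{BMS16} the cubic is written modulo $g_q$ as $\frac16(\tau-\beta)^3 - \frac b2(\tau-\beta)^2 - a(\tau-\beta)$. Their condition $a > \alpha^2/6 + |b|\alpha/2$ says that it is positive at $q_1$ and negative at $q_2$, which is interlacing. The stability conditions $\lambda_{\alpha,\beta,s}$ of \cite{BMT14, Sch15} are those with $b = 0$ and $a = (s+\frac16)\alpha^2$ for $s > 0$.

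The slope function of $\sigma_{q,t}$ is $f_t/g_q$. For $\lambda \in \R$ we have $f_t - \lambda g_q = f_{t^\lambda}$ for a triple $t^\lambda$ interlaced by $q$. Thus semistable objects of slope $\lambda$ for $\sigma_{q,t}$ are the same as semistable objects of slope zero for $\sigma_{q,t^\lambda}$.

\begin{lem}\label{lem:path}
Let $(q(\theta),t(\theta))$ be a continuous path along which $f_{t(\theta)}(E) = 0$, and assume that $E$ is stable at its starting point. Then either $E$ is stable on the whole path, or there is a first point at which $E$ is strictly semistable. In the second case, some Jordan--H\"older factor $F$ at that point does not satisfy $f_{t(\theta)}(F) = 0$ for all $\theta$.
\end{lem}

\begin{proof}
Stability is open and semistability is closed \cite[Section 9]{Bri08}. If all factors had slope zero on the whole path, they would be stable of slope zero slightly before that point. Then $E$ would not be stable there.
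\end{proof}

Taking $t$ constant shows that the category $\PP_t \subset \AA_q$ of $\sigma_{q,t}$-semistable objects of slope zero is independent of $q$. For $E \in \PP_t$ we get $g_q(E) = \sum_i x_i|g_q(t_i)| \geq 0$ for all $q$ interlacing $t$. Letting $q$ approach two of the three $t_i$ gives $x_1,x_2,x_3 \geq 0$. Both facts are from \cite{Li25}.

The $x_i$ are additive and the $\rho_i$ are subadditive in short exact sequences in $\PP_t$. Moreover,
\begin{equation}\label{eq:rank}
x_1 - x_2 + x_3 = \ch_0 = \rho_1 - \rho_2 + \rho_3.
\end{equation}

\subsection{Moving Two Roots}

For a linear form $u$ on polynomials of degree at most two, let $\Delta(u) = u(\tau)^2 - u(1)u(\tau^2)$.

\begin{lem}\label{lem:pencil}
Let $u = y\delta_b - z\delta_a$ with $a < b$ and $y,z \geq 0$.
\begin{enumerate}
\item There is a real analytic path $(a(\theta),b(\theta))$ through $(a,b)$ along which $a$ is non decreasing, $b$ is non increasing, $b-a$ decreases from $\infty$ to $0$, and $u = y(\theta)\delta_{b(\theta)} - z(\theta)\delta_{a(\theta)}$ with non negative and non decreasing functions $y,z$.
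\item Assume $u = \sum u_i$, where $u_i = y_i\delta_b - z_i\delta_a$ and $y_i,z_i \geq 0$. Then either all $u_i$ are multiples of $u$, or $0 \leq \Delta(u_i) < \Delta(u)$ for all $i$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\Delta(u) = yz(b-a)^2$, which gives (2). For (1) we may assume $u \neq 0$. Put $Y = u(\tau-a) = y(b-a)$ and $Z = u(\tau-b) = z(b-a)$, and solve the linear differential equations $\dot a = Y$, $\dot b = -Z$. They preserve the condition $u((\tau-a)(\tau-b)) = 0$, and give $Y = Y(0)e^{-u(1)\theta}$ and $Z = Z(0)e^{u(1)\theta}$. If $YZ > 0$, then $b-a$ decreases with speed at least $2\sqrt{YZ}$, a constant. Otherwise $b-a$ is a decreasing exponential function. Finally, $y-z$ and $yz(b-a)^2$ are constant, so $y$ and $z$ are non decreasing.
\end{proof}

We will also use the following remark. If $h$ is concave on $[0,1]$ and $h(0) = h(1) = 0$, then its periodic extension is subadditive. Indeed, for $x,x' \in [0,1]$ with $x+x' \leq 1$ this is immediate from concavity, and otherwise one applies the same fact to $h(1-x)$.

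\section{The Inequality in Tilt Stability}\label{sec:tilt}

\begin{proof}[Proof of Theorem \ref{thm:tilt}]
Since $g_q(E) = 0$, the class of $E$ restricts to a form $u = y\delta_{q_2} - z\delta_{q_1}$ on polynomials of degree at most two. We have $y+z > 0$, and $yz \geq 0$ by the Bogomolov inequality. The difference $y-z$ is the rank, so both $y$ and $z$ have fractional part $\varphi$. Put $a = \beta-\alpha\varphi$, $b = \beta+\alpha\varphi$, and
\[
w = \lfloor y\rfloor\delta_{q_2} - \lfloor z\rfloor\delta_{q_1} + \delta_b - \delta_a.
\]
Then $w$ also restricts to $u$, and
\[
\ch_3^\beta(w) = \frac{\alpha^2}{6}H^2\cdot\ch_1^\beta(E) - \frac{\alpha^3H^3}{3}\varphi(1-\varphi^2).
\]
The claim is therefore $\ch_3(E) \leq \ch_3(w) + \mathsf C\,\overline\Delta(E)^{1/2}$. The periodic function $\varphi(1-\varphi^2)$ is subadditive, so the claim for $E$ follows from the claim for its stable factors. We assume that $E$ is stable, and argue by induction on $\overline\Delta(E)$, whose values are discrete.

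Move $q$ along the path of Lemma \ref{lem:pencil} in the direction of decreasing $\alpha$. We show that the continuous function $\ch_3(w)$ does not increase. Either $y$ is constant or it is an integer only at isolated points, which we may ignore. At a given point, fix a cubic $p$ with $p' = \frac12(\tau-a)(\tau-b)$. Since $w$ is constant on polynomials of degree at most two,
\[
\frac{1}{H^3}\frac{d}{d\theta}\ch_3(w) = \frac{d}{d\theta}p(w) = \lfloor y\rfloor p'(q_2)\dot q_2 - \lfloor z\rfloor p'(q_1)\dot q_1 \leq 0.
\]
It is thus enough to prove the claim at a later point of the path, or in the limit. If $E$ stays stable, the claim in the limit follows from \eqref{eq:LLPZ}, because $\alpha^3\varphi(1-\varphi^2) \to 0$. Otherwise, consider the first point at which $E$ is strictly semistable. As in Lemma \ref{lem:path}, the forms of its stable factors are not all multiples of $u$. By Lemma \ref{lem:pencil} they have smaller discriminant, and induction applies.
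\end{proof}

\begin{rmk}
Let $X = \P^3$, let $q_1 < a < b < q_2$ be integers with $a+b = q_1+q_2$, and let $S$ be an integral surface of degree $b-a$. The sheaf $\OO_S(b)$ is $\nu_{\alpha,\beta}$-semistable. Indeed, it is so for $\alpha \gg 0$, and as long as $2\alpha > b-a$ it has $y < 1$, which excludes factors of positive rank. Hence
\[
\OO(q_2)^{\oplus m} \oplus \OO(q_1)^{\oplus n}[1] \oplus \OO_S(b)
\]
attains equality in Theorem \ref{thm:tilt} with $\mathsf C = 0$. This covers every rank and every rational $\varphi \in (0,1)$.
\end{rmk}

\section{The Inequalities in Bridgeland Stability}\label{sec:inequalities}

\subsection{The Monoid $\SS_t$}

A \emph{right surface class} is a class $\delta_b - \delta_a$ with $t_2 \leq a \leq b \leq t_3$ and $f_t(a) = f_t(b)$. A \emph{left surface class} is a class $\delta_a - \delta_b$ with $t_1 \leq a \leq b \leq t_2$ and $f_t(a) = f_t(b)$. In both cases we call $k = b-a$ the \emph{degree}.

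There is one right surface class of each degree $k \in [0,B]$. For $k > 0$, the third solution of $f_t(\tau) = f_t(a)$ has the form $t_1 - w$ with $w \geq 0$. Then $a+b = t_2+t_3+w$, and the condition $f_t(a) = f_t(b)$ becomes the equation in \eqref{eq:eta}. Evaluating $(\tau-t_1)(\tau-t_2)$ and $(\tau-t_2)(\tau-t_3)$ on $\delta_b - \delta_a$ shows that the point in \eqref{eq:eta} is the pair $(x_3,x_1)$ of this class. The reflection $\tau \mapsto -\tau$ exchanges left with right, $A$ with $B$, and $x_1$ with $x_3$.

\begin{lem}\label{lem:eta}
The function $\eta_{A,B}(x)$ is well defined, continuous in $(A,B,x)$, smooth for $x \notin \Z$, and subadditive in $x$. For $x \geq 0$ we have
\[
\eta_{A,B}(x) \leq \frac{B^2}{A^2}, \qquad \eta_{A,B}(x) \leq \frac{B^2}{A(A+2B)}\,x \leq \frac BA\,x.
\]
\end{lem}

\begin{proof}
The function $w(k)$ describes an arc of an ellipse. It is concave and decreasing, with $0 \leq w \leq B$ and $w' = -k/(3w+2A+B)$. The derivative of $k(A+B+w)$ is therefore at least $A$, so \eqref{eq:eta} is a graph over $[0,1]$. The function $kw$ is concave and vanishes at $k = 0$ and $k = B$. The region under the graph of $\eta_{A,B}$ over $[0,1]$ is a linear image of the region under the graph of $kw$. Hence $\eta_{A,B}$ is concave on $[0,1]$, and so subadditive. The bounds follow from $k,w \leq B$.
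\end{proof}

\begin{prop}\label{prop:monoid}
The set $\SS_t$ is the monoid generated by $\delta_{t_1}$, $-\delta_{t_2}$, $\delta_{t_3}$, and the left and right surface classes.
\end{prop}

\begin{proof}
Write $\eta = \eta_{A,B}$ and $\widetilde\eta = \eta_{B,A}$. By subadditivity $\SS_t$ is a monoid, and it clearly contains the first three generators. A right surface class has $x_1 = \eta(x_3)$, and then $\widetilde\eta(x_1) \leq \frac AB x_1 \leq x_3$. Left surface classes are symmetric.

Conversely, let $v$ satisfy \eqref{eq:criterion}. After subtracting
\[
n_1\delta_{t_1} - (n_1+n_3-\ch_0(v))\delta_{t_2} + n_3\delta_{t_3},
\]
we may assume that the rank, $n_1$, and $n_3$ are zero. For $\zeta \in [0,x_1]$ put $\xi(\zeta) = x_3 - \widetilde\eta(\zeta)$ and $h(\zeta) = x_1 - \zeta - \eta(\xi(\zeta))$. We have $\xi(x_1) \geq 0$ and $h(x_1) \leq 0$. Let $\zeta_0 \geq 0$ be minimal such that $\xi \geq 0$ on $[\zeta_0,x_1]$. Either $\zeta_0 = 0$ or $\xi(\zeta_0) = 0$, and in both cases $h(\zeta_0) \geq 0$. A zero of $h$ in $[\zeta_0,x_1]$ gives $\xi,\zeta \geq 0$ with
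\[
(x_1,x_3) = (\eta(\xi),\xi) + (\zeta,\widetilde\eta(\zeta)).
\]
As a class of rank zero, the first summand is $\lfloor\xi\rfloor(\delta_{t_3}-\delta_{t_2})$ plus a right surface class. The second is $\lfloor\zeta\rfloor(\delta_{t_1}-\delta_{t_2})$ plus a left surface class.
\end{proof}

\subsection{The Induction}\label{sec:induction}

Each inequality below is a closed condition on $t$, and passes from Jordan--H\"older factors to their extensions. It is therefore enough to treat a stable object $E \in \PP_t$. We will use the following scheme three times.

Fix $j \in \{1,2,3\}$, and let $k < l$ be the other two indices. We may assume $t_j \in \Q$. Indeed, if $x_k = x_l = 0$, then $t_j = \mu(E)$ is rational. Otherwise the derivative of $f_t(E)$ with respect to $t_k$ or $t_l$ is non zero. Hence $t$ is a limit of solutions of $f_t(E) = 0$ with $t_j$ rational, and $E$ is stable at the nearby ones.

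Define $u_E(p) = ((\tau-t_j)p)(E)$ for $p$ of degree at most two. Then
\[
u_E = x_l|t_l-t_j|\,\delta_{t_l} - x_k|t_k-t_j|\,\delta_{t_k}.
\]
For fixed rational $t_j$ the numbers $\Delta(u_E) \geq 0$ lie in a discrete set, and we argue by induction on them. Keep $t_j$ fixed, and move $(t_k,t_l)$ along the path of Lemma \ref{lem:pencil}. We move them apart if $j = 2$, and together if $j = 1$ or $j = 3$. This preserves the order of the $t_i$ and the equation $f_t(E) = 0$. It also preserves $f_t(F) = 0$ whenever $u_F$ is a multiple of $u_E$. By Lemmas \ref{lem:path} and \ref{lem:pencil} there are two cases.
\begin{enumerate}
\item[(a)] At some point of the path $E$ is semistable, and all its Jordan--H\"older factors have smaller $\Delta(u)$. By induction, the inequality holds for $E$ at that point.
\item[(b)] The object $E$ is stable along the whole path.
\end{enumerate}

\begin{prop}\label{prop:ranks}
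Every $E \in \PP_t$ satisfies $x_i \geq \rho_i(E)$ for $i = 1,2,3$.
\end{prop}

\begin{proof}
By \eqref{eq:rank} it suffices to treat $i = 1,3$. Take $j = 2$. By Lemma \ref{lem:pencil}, neither $x_1$ nor $x_3$ increases as $t_1$ and $t_3$ move apart. This settles case (a). In case (b), at least one of $t_1, t_3$ becomes unbounded. In the formulas below, $t$ and $x_i$ denote the initial values. Note that
\begin{equation}\label{eq:degree}
(\tau-t_2)(E) = Bx_3 - Ax_1.
\end{equation}

Assume that the smallest root tends to $-\infty$. Then $E \in \AA_q$ for all $q_1 < t_2$ and $q_2 \in (t_2,t_3)$. By Lemma \ref{lem:slopes} we have $H^{-2}(E) = 0$, so $\rho_1 = 0$, and $\mu^-(H^0(E)) \geq t_3$. For $q_1 \ll 0$ we have $\HH^{-1}_\beta(E) = H^{-1}(E)$, and thus $g_q(H^{-1}(E)) \leq 0$. Divide by $|q_1|$, and let $q_1 \to -\infty$ and $q_2 \to t_2$. This gives $(\tau-t_2)(H^{-1}(E)) \leq 0$. By \eqref{eq:degree},
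\[
Bx_3 \geq (\tau-t_2)(E) \geq (\tau-t_2)(H^0(E)) \geq B\rho_3.
\]

Assume that the largest root tends to $+\infty$. Then $E \in \AA_q$ for all $q_1 \in (t_1,t_2)$ and $q_2 > t_2$. By Lemma \ref{lem:slopes} we have $\rho_3 = 0$ and $\mu^+(H^{-2}(E)) \leq t_1$. For $q_2 \gg 0$ the objects $T = \HH^0_\beta(E)$ and $F = \HH^{-1}_\beta(E)$ do not depend on $q$. We have $H^{-1}(F) = H^{-2}(E)$, and $H^0(F)$ is the torsion subsheaf of $H^{-1}(E)$. Divide $g_q(T) \geq 0$ by $q_2$, and let $q_2 \to \infty$ and $q_1 \to t_2$. This gives $(\tau-t_2)(T) \leq 0$. Therefore
\[
Ax_1 \geq -(\tau-t_2)(E) \geq (\tau-t_2)(F) \geq -(\tau-t_2)(H^{-2}(E)) \geq A\rho_1. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:necessary}]
Take $j = 1$, so that $t_1$ is fixed, $\dot t_2 \geq 0 \geq \dot t_3$, and $B \to 0$. Consider the continuous function
\[
y = x_1 - \rho_1 - \eta_{A,B}(x_3)
\]
on the part of the path where $E$ is semistable. Assume for a contradiction that its initial value is negative.

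Put $m_3 = \lfloor x_3\rfloor$ and $m_2 = \rho_1 + m_3 - \ch_0(E)$. Proposition \ref{prop:ranks} gives $m_3 \geq \rho_3$, and so $m_2 \geq \rho_2 \geq 0$. Let $\delta_b - \delta_a$ be the right surface class with third coordinate $x_3 - m_3$. If this number is zero, take $a = b$ to be the midpoint of $[t_2,t_3]$. The class of $E$ is
\begin{equation}\label{eq:expansion}
v = (\rho_1+y)\delta_{t_1} - (m_2+y)\delta_{t_2} + m_3\delta_{t_3} + \delta_b - \delta_a,
\end{equation}
because both sides are killed by $f_t$ and have the same $x_1$, $x_3$, and rank.

The analytic function $x_3$ is either constant or an integer only at isolated points. Away from such isolated points, $m_2$ and $m_3$ are locally constant, and we can differentiate \eqref{eq:expansion}. Evaluate the derivative on a cubic $p$ with $p' = (\tau-a)(\tau-b)$. The terms with $\dot a$ and $\dot b$ drop out, and we obtain
\[
\dot y\,\bigl(p(t_2)-p(t_1)\bigr) = -(m_2+y)\,p'(t_2)\,\dot t_2 + m_3\,p'(t_3)\,\dot t_3 \leq -y\,p'(t_2)\,\dot t_2.
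\]
The function $p'$ is positive and decreasing on $[t_1,t_2)$. Hence $p(t_2)-p(t_1)$ is positive and at least $Ap'(t_2)$. As long as $y < 0$, it follows that $A\dot y \leq -y\dot A$. In other words, $Ay$ does not increase. Since $A$ is bounded, $y$ stays below a fixed negative number.

This contradicts case (a). In case (b), we have $y \geq -B^2/A^2$ by Proposition \ref{prop:ranks} and Lemma \ref{lem:eta}, and the right hand side tends to zero. This is again a contradiction, and the first inequality is proved.

Apart from Section \ref{sec:induction} and Proposition \ref{prop:ranks}, the argument only involved the class of $E$. The second inequality therefore follows by taking $j = 3$ and applying $\tau \mapsto -\tau$ to the computation. Finally, \eqref{eq:criterion} holds with $n_1 = \rho_1$ and $n_3 = \rho_3$ by \eqref{eq:rank}.
\end{proof}

\section{Stable Objects on $\P^3$}\label{sec:p3}

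In this section $X = \P^3$. Suppose that Theorem \ref{thm:sufficient} fails for some $\varepsilon$. Then there is a sequence of counterexamples $(t,v)$ with $N = t_3-t_1 \to \infty$. After twisting by line bundles and passing to a subsequence, we may assume that $t/N$ converges to a triple $\overline t$ of distinct numbers, that $\ch_0(v)$, $n_1$, $n_3$ are constant, and that
\[
(\ch_0(v), \ch_1(v)/N, \ch_2(v)/N^2, \ch_3(v)/N^3) \to \overline v.
\]
The class $\overline v$ satisfies \eqref{eq:criterion} for $\overline t$ with margin $\varepsilon$. We will construct a stable object of class $v$ in $\PP_t$ for all large $N$.

All statements in this section are meant for large $N$ in this sequence. The letters $c$ and $\kappa$ denote positive constants independent of $N$, which may be decreased finitely many times.

\subsection{Estimates for Semistable Objects}

Put $f = f_t$, and let $q_1 < q_2$ be its critical points, so that $g = g_q = f'$. We work in $\AA = \AA_q$ with the slope $\lambda = f/g$. A skyscraper sheaf has $f = 1$ and $g = 0$. Let
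\[
J_1 = (-\infty,q_1), \quad J_2 = (q_1,q_2), \quad J_3 = (q_2,\infty), \qquad \epsilon_i = (-1)^{i-1}.
\]
On $J_i$ we have $\epsilon_i g > 0$, and $f/g$ increases from $-\infty$ to $\infty$. It takes the value $\lambda$ at $t_i^\lambda$. By Proposition \ref{prop:ranks}, a semistable object $F$ of finite slope $\lambda$ has class
\begin{equation}\label{eq:finite}
\sum_i \epsilon_i x_i\delta_{t_i^\lambda}, \qquad x_i \geq \rho_i(F).
\end{equation}
If $F$ has infinite slope, then $\HH^0_\beta(F)$ is zero dimensional, and $\HH^{-1}_\beta(F)$ is zero or tilt semistable of slope zero. By Lemma \ref{lem:slopes} and the BMT inequality, $F$ has class
\begin{equation}\label{eq:infinite}
x_1\delta_{q_1} - x_2\delta_{q_2} + e\,[\mathrm{pt}], \qquad x_1 \geq \rho_1(F), \quad x_2 \geq \rho_2(F), \quad e \geq 0,
\end{equation}
and $\rho_3(F) = 0$. Here $x_1 = x_2 = 0$ only if $F$ is a zero dimensional sheaf. In particular, subobjects and quotients of zero dimensional sheaves in $\AA$ are zero dimensional sheaves.

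\begin{lem}\label{lem:mass}
Let $F \in \AA$ be semistable, and put $m(F) = |f(F)| + Ng(F)$.
\begin{enumerate}
\item If $F$ is not a zero dimensional sheaf, then $m(F) \geq cN$.
\item Let $S$ be an integral surface whose degree is at least a fixed positive multiple of $N$. If $F$ is non zero at the generic point of $S$, then $m(F) \geq cN^3$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $|f(\tau)| + N|g(\tau)| \geq c(N+|\tau|)^3$ for all $\tau \in \R$. Together with \eqref{eq:finite} and \eqref{eq:infinite} this gives
\begin{equation}\label{eq:mass}
m(F) \geq cN^3\rho_i(F) \quad (i = 1,2,3), \qquad m(F) \geq cN^{3-k}|\ch_k(F)| \quad (k = 0,1,2).
\end{equation}
In (1), one of the integers $\ch_0$, $\ch_1$, $2\ch_2$ is non zero, and the claim follows.

In (2) we may assume that all $\rho_i$ vanish. Then $H^{-2}(F) = 0$, and one of the torsion sheaves $H^{-1}(F)$, $H^0(F)$ has $\ch_1 \geq \deg S$. If the slope is infinite, then $H^0(F)$ is zero dimensional, and \eqref{eq:mass} with $k = 1$ applies. Assume that the slope $\lambda$ is finite. Define $q'$ by moving whichever of $q_1,q_2$ is farther from $t_2^\lambda$ halfway towards $t_2^\lambda$. Then $F \in \PP_{t^\lambda} \subset \AA_{q'}$. Torsion sheaves lie in every $\Coh^\beta$, so $g_{q'}(H^0(F)) \geq 0 \geq g_{q'}(H^{-1}(F))$. Thus, by \eqref{eq:mass},
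\[
|g_{q'}(H^j(F))| \leq g_{q'}(F) = O(m(F)/N)
\]
for $j = -1,0$, and the same holds for $q$. On a torsion sheaf, $|g_q - g_{q'}| \geq \frac18(q_2-q_1)\ch_1$. Therefore $\deg S = O(m(F)/N^2)$.
\end{proof}

We call an object of $\AA$ \emph{low} if all its Harder--Narasimhan slopes are at most $-\kappa N$, and \emph{high} if they are all at least $\kappa N$. The zero object is both. If $K$ is low or high, then
\begin{equation}\label{eq:lowhigh}
|f(K)| \geq c\, m(F) \quad \text{for each Harder--Narasimhan factor $F$ of $K$.}
\end{equation}

\subsection{Line Bundles and Their Modifications}

Let $L \in \AA$ be isomorphic to a shift of a line bundle at the generic point of $\P^3$. We call a subobject $K \subset L$ \emph{thin} if $K \to L$ is zero at the generic point, and \emph{thick} otherwise. Subobjects of thin subobjects are thin, and a subobject containing a thick one is thick. We say that $L$ is \emph{robust} if every thin subobject is low, and the quotient by every thick subobject is high.

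In the next two lemmas, $a \in J_i$ is an integer with $a = O(N)$ at distance at least $cN$ from $q_1$ and $q_2$.

\begin{lem}\label{lem:line_bundles}
The object $L = \OO(a)[3-i] \in \AA$ is robust.
\end{lem}

\begin{proof}
First, $L$ is stable. By \cite[Proposition 4.1]{Sch15} line bundles are stable for all $\lambda_{\alpha,\beta,s}$, so $L$ is stable in $\PP_{t'}$ for some $t'$ with $t'_i = a$. For any such $t'$, all Jordan--H\"older factors would have class proportional to $\delta_a$. By Lemma \ref{lem:path}, $L$ is stable for all such $t'$.

Let $h = f - \lambda_0 g$ with $\lambda_0 = \pm\kappa N$. For $a' \neq a$ in the closure of $J_i$, the difference quotient of $\epsilon_i f$ between $a$ and $a'$ is at least $c(N+|a'|)^2$, while that of $g$ is $O(N+|a'|)$. So for small $\kappa$,
\begin{equation}\label{eq:monotone}
\epsilon_i h(a') - \epsilon_i h(a) \text{ has the same sign as } a'-a.
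\end{equation}
Note that $h(L) = \epsilon_i h(a)$.

Let $K$ be thick, and take $\lambda_0 = \kappa N$. It is enough to prove $h(L/K) \geq 0$, since this then applies to all quotients of $L/K$. If $h(L) \geq 0$, it follows from the stability of $L$. Otherwise, all Harder--Narasimhan factors of $K$ have $h < 0$. One of them, say $F$, has $\rho_i(F) \geq 1$. Its slope $\lambda$ is at most that of $L$, so $a' = t_i^\lambda \leq a$. By \eqref{eq:finite} we have $g(F) \geq |g(a')|$. Hence
\[
h(K) \leq h(F) = (\lambda-\lambda_0)g(F) \leq (\lambda-\lambda_0)|g(a')| = \epsilon_i h(a') \leq h(L).
\]

Let $K$ be thin, and take $\lambda_0 = -\kappa N$. It is enough to prove $h(K) \leq 0$, and we may assume $h(L) > 0$. Then all Harder--Narasimhan factors of $L/K$ have $h > 0$, and one of them, say $F$, has $\rho_i(F) \geq 1$. If its slope $\lambda$ is finite, then $h(F) \geq \epsilon_i h(a')$ for $a' = t_i^\lambda \geq a$ by \eqref{eq:finite}. If it is infinite, then $i \leq 2$, and the same holds for $a' = q_i$ by \eqref{eq:infinite}. By \eqref{eq:monotone} we get $h(L/K) \geq h(F) \geq h(L)$.
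\end{proof}

Let $Z$ be a set of $O(N^{5/2})$ general points. Let $C$ be a possibly empty union of $D = O(N^{5/4})$ general lines through a point, disjoint from $Z$, and put $W = C \cup Z$. The ideal sheaves $\II_Z$ and $\II_C$ have regularity $O(N^{5/6})$ and $O(N^{5/8})$, the latter because $C$ is a cone over general points in $\P^2$. Tensoring their linear resolutions shows that $\II_W$ is $R$-regular for some $R = O(N^{5/6})$. Moreover,
\begin{equation}\label{eq:curve}
f(\OO_C(a)) = O(ND + D^{3/2}) = O(N^{9/4}).
\end{equation}

\begin{lem}\label{lem:modified}
If $i = 3$, then $\II_W(a)$ lies in $\AA$ and is robust. If $i = 1$, the same holds for $\II_Z^\vee(a)[2]$.
\end{lem}

\begin{proof}
Let $L = \II_W(a)$. It has a resolution whose term in degree $-j$ is a sum of copies of $\OO(a-R-j) \in \AA$, for $0 \leq j \leq 3$. It is also the fiber of the morphism $\OO(a) \to \OO_W(a)$ in $\AA$. These two descriptions show that $L$ is a subobject of $\OO(a)$ in $\AA$ with quotient $\OO_W(a)$, and that it is a quotient of a sum of copies of $\OO(a-R)$.

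A morphism from $K \in \AA$ to a line bundle factors through $H^0(K)$. Hence thin subobjects of $L$ and of $\OO(a-R)$ are zero. Assume that $Q = L/K$ is non zero and semistable of slope less than $\kappa N/2$ for a thick $K$. There is a non zero morphism $\OO(a-R) \to Q$. Its image is not high, so by Lemma \ref{lem:line_bundles} its kernel is thin, and therefore zero. Thus $g(Q) \geq g(a-R) \geq cN^2$. On the other hand $\OO(a)/K$ is high, which gives
\[
f(Q) \geq \kappa Ng(Q) - f(\OO_W(a)) = \kappa Ng(Q) - O(N^{5/2}).
\]
This is a contradiction. So $L$ is robust after replacing $\kappa$ by $\kappa/2$.

Now let $L = \II_Z^\vee(a)[2]$. There is an exact sequence $0 \to \OO(a)[2] \to L \to \OO_Z \to 0$ in $\AA$. The dual of the linear resolution embeds $L$ into a sum of copies of $\OO(a+R)[2]$. For $K \subset L$ let $K_0 = K \cap \OO(a)[2]$. If $K$ is thick, then $L/K$ is an extension of a zero dimensional sheaf by $\OO(a)[2]/K_0$, and so it is high. Assume that $K \neq 0$ is thin and semistable of slope greater than $-\kappa N/2$. There is a non zero morphism $K \to \OO(a+R)[2]$. Its image is not low, so it is thick. The projection to the cokernel is then generically zero, and it vanishes because $H^{-2}$ of the cokernel is torsion free. Thus $g(K) \geq g(a+R) \geq cN^2$. But $K_0$ is low, so $f(K) \leq -\kappa Ng(K) + |Z|$. This is again a contradiction.
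\end{proof}

\subsection{The Building Blocks}

We use five types of objects $G \in \AA$, one for each type of generator of $\SS_{\overline t}$. Each of them has its own set $Z$.
\begin{enumerate}
\item[(I)] $G = \II_Z(a)$, where $a/N \to \overline t_3$.
\item[(II)] $G = \II_Z^\vee(a)[2]$, where $a/N \to \overline t_1$.
\item[(III)] $G = \II_W(b)/\OO(a)$, where $(a,b)/N$ converges to the pair defining a right surface class of degree strictly between $0$ and $\overline t_3 - \overline t_2$. The inclusion of $\OO(a)$ is given by an integral surface $S \supset W$ of degree $b-a$, which exists by Bertini's theorem as $b-a > R$. There is an exact sequence
\[
0 \to \II_W(b) \to G \to \OO(a)[1] \to 0.
\]
\item[(IV)] $G$ is the extension
\[
0 \to \OO(b)[1] \to G \to \II_Z^\vee(a)[2] \to 0
\]
defined by the dual of a non zero morphism $\OO(-b) \to \II_Z(-a)$. Here $(a,b)/N$ converges to the pair defining a left surface class of degree strictly between $0$ and $\overline t_2 - \overline t_1$.
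\item[(V)] $G$ is an extension
\[
0 \to G' \to G \to \OO(a')[1] \to 0,
\]
where $G'$ is of type (III) with $W = Z$, the integer $a'$ satisfies $a'/N \to \overline t_2$, and $f(\OO(a')[1]) \sim N^{5/2}$. The extension is given by a morphism $\OO(a') \to G'$ induced by a section of $\II_Z^2(b-a')$ that does not vanish identically on $S$. Such a section exists since $b-a' \geq 2R$.
\end{enumerate}
In all cases $G$ has a non zero morphism to $\OO_P$ for each $P \in Z$, and $G$ is not zero dimensional.

\begin{prop}\label{prop:blocks}
Let $G$ be of one of these types, and assume $0 < f(G) \leq 1$. For any non zero subobject $K \subset G$, either $G/K$ is a zero dimensional sheaf or $f(K) \leq -cN$.
\end{prop}

\begin{proof}
If $K$ is low or $G/K$ is high, the claim follows from \eqref{eq:lowhigh} and Lemma \ref{lem:mass}(1). For types (I) and (II) one of these holds by Lemma \ref{lem:modified}.

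We show that one of them also holds for types (III) and (IV), regardless of the value of $f(G)$. Write the defining sequence as $0 \to L' \to G \to L'' \to 0$. Both ends are robust, and $L'' \to L'[1]$ is an isomorphism at the generic point. Since $f$ is positive on $(t_1,t_2)$ and negative on $(t_2,t_3)$, we have $f(L') \leq -cN^3$. Let $K' = K \cap L'$, and let $K''$ be the image of $K$ in $L''$. The morphism $K'' \to L'[1]$ factors through $K'[1]$. Hence, if $K''$ is thick, so is $K'$, and $G/K$ is high. Assume that $K''$ is thin, and so low. Either $K'$ is low, or $L'/K'$ is high and $f(K') \leq f(L') \leq -cN^3$. Since $g(K') = O(N^2)$, both cases give $f(K) \leq -\kappa Ng(K)$ after decreasing $\kappa$. The same applies to all subobjects of $K$. Thus $K$ is low.

For type (V), put $L = \OO(a')[1]$, $K' = K \cap G'$, and let $K''$ be the image of $K$ in $L$. We know that $K'$ is low or $G'/K'$ is high, and that $K''$ is low or $L/K''$ is high. Only the two mixed cases remain. If $G'/K'$ is high and $K''$ is low, then
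\[
f(K) \leq f(G') = f(G) - f(L) \leq -cN^{5/2}.
\]
Finally, let $K'$ be low and $L/K''$ high. The morphism $L \to G'[1]$ is non zero at the generic point of $S$, and its restriction to $K''$ factors through $K'[1]$. So $K'$ or $L/K''$ is non zero at that point, and the same is true for one of its Harder--Narasimhan factors. By \eqref{eq:lowhigh} and Lemma \ref{lem:mass}(2),
\[
f(K) = f(K') + f(L) - f(L/K'') \leq O(N^{5/2}) - cN^3. \qedhere
\]
\end{proof}

\begin{prop}\label{prop:decomposition}
There are an integer $p$ independent of $N$, a set $Z_0$ of $p$ points, and objects $G_1,\ldots,G_p$ of types (I)--(V) with the following properties.
\begin{enumerate}
\item Each set $Z$ used in their construction contains $Z_0$.
\item The integers $\ch_1(G_j)$ are pairwise distinct.
\item We have $0 < f(G_j) \leq 1$ for all $j$.
\item We have $\sum_j \ch_k(G_j) = \ch_k(v)$ for $k = 0,1,2$.
\end{enumerate}
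\end{prop}

\begin{proof}
We first decompose $\overline v$. Subtract from it $\lfloor x_2(\overline v)\rfloor + 1$ copies of a right surface class and one left surface class, all of small positive degree. We call these summands \emph{short}. Because of the margin, the remainder lies in $\SS_{\overline t}$, and Proposition \ref{prop:monoid} applies to it. A surface class of degree zero can be dropped, and one of maximal degree is a sum of two other generators. We obtain $\overline v = \sum \overline w_j$, where each $\overline w_j$ is either some $\epsilon_i\delta_{\overline t_i}$ or a surface class of non extremal degree. The generator $-\delta_{\overline t_2}$ occurs at most $\lfloor x_2(\overline v)\rfloor$ times.

Now let the points of evaluation in all summands vary freely, and call the resulting classes $w_j$. The map to the numbers
\begin{equation}\label{eq:submersion}
\ch_1\Bigl(\sum w_j\Bigr), \qquad \ch_2\Bigl(\sum w_j\Bigr), \qquad f_{\overline t}(w_j) \text{ for all } j
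\end{equation}
is a submersion at $(\overline w_j)$. Indeed, $f'_{\overline t}$ is non zero at all points of evaluation, so the $f_{\overline t}(w_j)$ vary independently. They stay zero if we change the degrees of a short right and a short left surface class. This moves $(\ch_1,\ch_2)$ in directions close to $(1,\overline q_2)$ and $-(1,\overline q_1)$, where $\overline q = \lim q/N$. These directions are linearly independent.

By the implicit function theorem, we can replace $\overline t$ by $t/N$ in \eqref{eq:submersion} and prescribe nearby values. After rescaling by $N$, we get classes $w_j$ with real points of evaluation, converging to $\overline w_j$ in the scaled sense, such that
\[
\ch_1\Bigl(\sum w_j\Bigr) = \ch_1(v), \qquad \ch_2\Bigl(\sum w_j\Bigr) = \ch_2(v) + N^{5/4}, \qquad f(w_j) = \pm N^{5/2}.
\]
We choose the negative sign if $\overline w_j$ is $\delta_{\overline t_1}$ or a left surface class, and the positive sign otherwise.

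Group each summand of type $-\delta_{\overline t_2}$ with its own short right surface class, and let every other summand form a group by itself. At least one short right surface class remains alone. Let $p$ be the number of groups. Move all points of evaluation by $O(1)$ to integers, in such a way that the total $\ch_1$ is preserved and the groups have pairwise distinct $\ch_1$. This changes $\ch_2$ by $O(N)$ and each $f(w_j)$ by $O(N^2)$. Now $\sum w_j$ and $v$ are integral classes with the same $\ch_0$ and $\ch_1$. Hence
\[
D = \ch_2\Bigl(\sum w_j\Bigr) - \ch_2(v) \sim N^{5/4}
\]
is a positive integer.

Realize each group by an object of the corresponding type. For one short right surface class that is alone in its group, let $C$ consist of $D$ lines. In all other cases let $C$ be empty. This gives (2) and (4). By \eqref{eq:curve}, the curve changes $f$ only by $O(N^{9/4})$. Each point of $Z$ lowers $f$ by one in types (I), (III), and (V), and raises it by one in types (II) and (IV). By our choice of signs, (3) holds for suitable cardinalities $|Z|$ of order $N^{5/2}$. These exceed $p$, so we can also arrange (1).
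\end{proof}

\subsection{Gluing}

\begin{proof}[Proof of Theorem \ref{thm:sufficient}]
Let $G_1,\ldots,G_p$ be as in Proposition \ref{prop:decomposition}. In $K_0(\P^3)$ we have $\sum[G_j] = v + m[\mathrm{pt}]$ for an integer $m$. Since $f(v) = 0$, we get $m = \sum f(G_j)$ and $0 < m \leq p$. Choose a subset $Y \subset Z_0$ of $m$ points. Skyscraper sheaves are simple in $\AA$, so there is an epimorphism $G_j \to \OO_Y$ for every $j$. The object
\[
E = \ker\bigl(G_1 \oplus \cdots \oplus G_p \to \OO_Y\bigr) \in \AA
\]
has class $v$. To prove that it is stable, let $K \subset E$ be non zero with $f(K) \geq 0$. We show $K = E$.

Filter $K$ by its intersections with $G_1 \oplus \cdots \oplus G_j$, and let $K_j \subset G_j$ be the graded pieces. By Proposition \ref{prop:blocks}, every subobject of $G_j$ has $f \leq f(G_j) \leq 1$. Since $f(K) \geq 0$, the same proposition shows that for each non zero $K_j$ the quotient $G_j/K_j$ is zero dimensional, of some length $e_j \leq m$.

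Let $j$ be minimal with $K_j \neq 0$. Then $K_j$ is itself a subobject of $K$. We claim that its projection to $G_i$ vanishes for $i < j$. Otherwise, let $I \neq 0$ be the image of this projection and $I'$ its kernel. We have $f(I) + f(I') > -m$, so both terms exceed $-m-1$. By Proposition \ref{prop:blocks}, the quotient $G_i/I$ is zero dimensional, and either $I' = 0$ or $G_j/I'$ is zero dimensional. In the first case $\ch_1(G_i) = \ch_1(G_j)$. In the second case $I$, and hence $G_i$, is zero dimensional. Both are impossible.

Thus $K_j$ lies in $E \cap G_j = \ker(G_j \to \OO_Y)$, and $e_j \geq m$. Therefore
\[
0 \leq f(K) = \sum_{K_i \neq 0}\bigl(f(G_i) - e_i\bigr) \leq \sum_{K_i \neq 0} f(G_i) - m \leq 0.
\]
Equality forces all $K_i$ to be non zero and $\sum e_i = m$. Hence $K = E$. This contradicts the choice of the sequence $(t,v)$.
\end{proof}

\section{Walls on $\P^3$}\label{sec:walls}

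\subsection{Counting Walls}

Let $\gamma(\theta) = (\alpha(\theta),\beta(\theta),s(\theta))$, for $\theta \in [0,1]$, be a smooth path of parameters for $\lambda_{\alpha,\beta,s}$, and put $\gamma_N = (N\alpha,N\beta,s)$. For a class $w$ let $w^{(N)} = (\ch_k(w)/N^k)_k$. Let $v_N \in K_0(\P^3)$ be a sequence with $v_N^{(N)} \to \overline v \in \Z\times\R^3$ as $N \to \infty$. Assume that the central charge of $\overline v$ has positive imaginary part along $\gamma$. Then $\overline v$ has finite slope at $\gamma(\theta)$, and this slope determines a triple $t(\theta)$. Define
\[
\Omega = \{w \in \Z\times\R^3 : w \in \SS_{t(\theta)} \text{ and } \overline v - w \in \SS_{t(\theta)} \text{ for some } \theta \in [0,1]\}.
\]
Let $\mathcal W_N$ be the set of $w \in K_0(\P^3)$ for which, at some point of $\gamma_N$, there is an exact sequence $0 \to F \to E \to G \to 0$ of non zero semistable objects of the same slope with $[F] = w$ and $[E] = v_N$. We use Lebesgue measure on each copy of $\R^3$.

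\begin{thm}\label{thm:walls}
The set $\Omega$ is compact. For all $w \in \Z\times\R^3$ outside a set of measure zero, and any classes $w_N \in K_0(\P^3)$ with $w_N^{(N)} \to w$, we have for large $N$
\[
w_N \in \mathcal W_N \iff w \in \Omega.
\]
Consequently, $|\mathcal W_N| = \vol(\Omega)N^6 + o(N^6)$.
\end{thm}

\begin{proof}
The triple of $v_N$ at $\gamma_N(\theta)$ is $Nt_N(\theta)$, where $t_N \to t$ uniformly. If $w \in \mathcal W_N$, then by Theorem \ref{thm:necessary} both $w^{(N)}$ and $(v_N-w)^{(N)}$ lie in $\SS_{t_N(\theta)}$ for some $\theta$. The coordinates $x_i(w)$ lie between $0$ and $x_i(v_N)$, and the condition $w \in \SS_t$ is closed in $(t,w)$. So the rescaled sets $\mathcal W_N$ are uniformly bounded, and all their limit points lie in $\Omega$. For the same reasons $\Omega$ is compact.

Consider the three dimensional manifold
\[
I = \{(\theta,w) \in [0,1]\times\Z\times\R^3 : f_{t(\theta)}(w) = 0\}
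\]
and its projection to $\Z\times\R^3$. The critical points are those with $\partial_\theta f_{t(\theta)}(w) = 0$, and by Sard's theorem their image has measure zero. For fixed $\theta$, the classes in $\SS_{t(\theta)}$ that do not satisfy \eqref{eq:criterion} with any positive margin lie on countably many graphs of continuous functions. Hence the points of $I$ at which this happens for $w$ or $\overline v - w$, or at which $\theta \in \{0,1\}$, also have an image of measure zero.

Let $w \in \Omega$ lie outside these images, and choose $\theta$ as in the definition of $\Omega$. The function $f_{t(\cdot)}(w)$ changes sign at $\theta$. So there are $\theta_N \to \theta$ with $f_{Nt_N(\theta_N)}(w_N) = 0$. For large $N$, Theorem \ref{thm:sufficient} applies at this triple to both $w_N$ and $v_N - w_N$, with an $\varepsilon$ independent of $N$. The direct sum of the two stable objects shows $w_N \in \mathcal W_N$.

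The classes of a given rank in $K_0(\P^3)$ form a translate of a lattice of covolume one in $\R^3$. After rescaling, the covolume is $N^{-6}$. The count follows by dominated convergence.
\end{proof}

Classes proportional to $v_N$, which do not define walls, contribute only $O(N^3)$ elements. The volume of $\Omega$ is positive as soon as there is a $\theta$ with $\dot t(\theta) \neq 0$ at which $\overline v$ satisfies \eqref{eq:criterion} with a positive margin. Indeed, the sums of a left and a right surface class of small degree then fill an open subset of the moving plane $\{\ch_0 = 0,\ f_{t(\theta)} = 0\}$ and lie in $\Omega$. This plane does move if $\ch_0(\overline v) \neq 0$, since together with $\overline v$ it determines $t(\theta)$. If $\ch_0(\overline v) = 0$, the same conclusion requires the additional assumption that the plane moves.

\subsection{Points}

Let $v_N = (1,0,0,-n)$ be the class of the ideal sheaf of $n = N^3$ points, so that $\overline v = (1,0,0,-1)$. Consider any triple with $t_1t_2t_3 = -6$ and $t_3 = -b < 0$. Then
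\[
x_1 = \frac{b(b+B)}{A(A+B)}, \qquad x_3 - 1 = \frac{b(b+A+2B)}{B(A+B)}.
\]
Lemma \ref{lem:eta} gives
\[
\eta_{A,B}(x_3) \leq \frac{B^2}{A(A+2B)}(x_3-1) < x_1, \qquad \eta_{B,A}(x_1) \leq \frac AB x_1 < x_3 - 1.
\]
Thus \eqref{eq:criterion} holds with $(n_1,n_3) = (0,1)$ and a positive margin. Let $\gamma$ be a path along which $t(\theta)$ is not constant and $t_3(\theta) < 0$. For large $n$, there are stable objects of class $(1,0,0,-n)$ at every point of $\gamma_N$. The number of classes defining actual walls on $\gamma_N$ is asymptotic to $\vol(\Omega)\,n^2$, with $\vol(\Omega) > 0$.

\end{document}
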